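# Class numbers prime to ℓ with arbitrary local conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a totally real field and $\ell$ an odd prime. We prove that infinitely many CM quadratic extensions of $F$ have relative class number prime to $\ell$ and arbitrarily prescribed completions at finitely many places. For $F=\mathbb Q$ this removes all the hypotheses from a theorem of Wiles. We deduce the classification of Ramanujan-type congruences for Hurwitz class numbers expected by Beckwith, Raum and Richter. We also raise the exponent $1/2$ in the Kohnen–Ono lower bound to $2/3$ along a sequence $X\to\infty$.

## 1. Introduction

### Previous results

Let $\ell$ be an odd prime. Hartung [Ha] showed that infinitely many imaginary quadratic fields have class number prime to $\ell$. One would like to prescribe in addition finite sets $S_+,S_-,S_0$ of split, inert and ramified primes.

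For $\ell=3$ this can be done by the Davenport–Heilbronn method [BV]. Bruinier [Br] treated conditions at primes $q\not\equiv0,\pm1\pmod\ell$. The best general result is due to Wiles [W]. It requires the primes to be odd, and excludes

- $q\in S_+$ with $q\equiv-1\pmod\ell$;
- $q\in S_0$ with $q\equiv1\pmod\ell$;
- $q\in S_-$ with $q\equiv1\pmod\ell$ and $q\equiv3\pmod4$.

Beckwith, Raum and Richter [BRR2] removed the first exclusion when $S_-=S_0=\emptyset$.

For $\ell\ge5$, Kohnen and Ono [KO] found $\gg\sqrt X/\log X$ fields of absolute discriminant at most $X$ with class number prime to $\ell$. Beckwith [Be] obtained this bound with local conditions of Wiles's type.

For CM extensions of a totally real field $F$, the results of Naito [N], Takai and Hoàng (see [Ho]) leave out finitely many $\ell$, depending on $F$. Hoàng also covers every odd $\ell$ for more than 20,000 real quadratic fields by computation. As I recall, [W] also contains a totally real version under further hypotheses.

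### New results

For a CM quadratic extension $K/F$, put $h^-(K)=h(K)/h(F)$.

**Theorem A.** *Let $F$ be a totally real field, $\ell$ an odd prime, and $S$ a finite set of finite places of $F$. For each $v\in S$ let $K_v$ be a quadratic étale $F_v$-algebra. There are infinitely many CM quadratic extensions $K/F$ such that*
$$\ell\nmid h^-(K)\qquad\text{and}\qquad K\otimes_FF_v\cong K_v\quad\text{for all }v\in S.$$

The set $S$ may contain places above $2$ and $\ell$, and $\ell$ may ramify in $F$.

**Corollary.** *For every such $F$ and $\ell$, infinitely many CM quadratic extensions $K/F$ have $\lambda^-=\mu^-=0$ in their cyclotomic $\mathbb Z_\ell$-extension.*

Next let $H(m)$ be the Hurwitz class number. Write $m>0$ as $Df^2$, where $-D$ is a fundamental discriminant and $f\in\frac12\mathbb Z$. For a prime $p$ and $k=v_p(f)$, put
$$e_p(m)=\sigma(p^k)-\left(\tfrac{-D}{p}\right)\sigma(p^{k-1}),$$
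where the divisor sum $\sigma$ is zero on non-integers. The classical class number formula is
$$H(m)=H(D)\prod_pe_p(m).\tag{1}$$

**Theorem B.** *Let $\ell\ge5$ be prime, $a\ge1$ and $b\in\mathbb Z$. The following are equivalent.*

1. *$H(m)\equiv0\pmod\ell$ for all positive $m\equiv b\pmod a$.*
2. *There is a prime $p\mid a$ such that $\ell\mid e_p(m)$ for all positive $m\equiv b\pmod{p^{v_p(a)}}$.*

Thus (1) explains every Ramanujan-type congruence for $H$. This was expected in [BRR1], and the "non-holomorphic" case was settled in [BRR2].

**Theorem C.** *Let $\ell\ge5$ be prime, and prescribe completions at finitely many primes. Let $\mathcal D(X)$ be the set of $D\le X$ such that $-D$ is the discriminant of an imaginary quadratic field with these completions and with class number prime to $\ell$. For all large $X$,*
$$\#\mathcal D(X)\gg\frac{X^{1/2}}{\log X}\qquad\text{and}\qquad\sum_{D\in\mathcal D(X)}D^{-1/2}\gg\frac{X^{1/6}}{\log X}.$$
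*Consequently*
$$\limsup_{X\to\infty}\frac{\#\mathcal D(X)}{X^{2/3}/\log X}>0.$$

To my knowledge the last two statements are new even without local conditions. I do not obtain the exponent $2/3$ for every $X$.

### Method

The plan resembles that of Atkin and Garvan [AG, §§5–6]. They study a non-modular statistic, the rank of partitions, through an exact identity that places weighted sums of it in a finite-dimensional space built from modular forms. They count dimensions, reduce modulo a prime, and use linear independence to test whether a congruence can hold.

We study class numbers, with sums such as $\sum_tH(4n-t^2)$ in place of rank moments. The trace formula of a definite quaternion algebra takes the role of their rank–crank PDE. Naito and Wiles also used trace formulas for this problem.

The new step is the dimension count. If all the class numbers in question were divisible by $\ell$, every mod $\ell$ Hecke eigensystem would occur with weighted multiplicity divisible by $\ell$. We impose *more* local conditions until one eigensystem has multiplicity exactly one. For this we use Ramakrishna's auxiliary primes [Ra], as developed by Taylor [T2] and Khare–Ramakrishna [KR], and the level-raising argument of Ribet and Taylor [T1]. We prove the versions we need.

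## 2. Standard results used

Let $n=[F:\mathbb Q]$. Write $G_F$ and $G_v$ for the absolute Galois groups of $F$ and $F_v$. Let $\varepsilon$ be the $\ell$-adic cyclotomic character and $\omega$ its reduction. Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$.

Let $\mathcal A$ be the set of cuspidal automorphic representations of $\mathrm{PGL}_2(\mathbb A_F)$ of parallel weight two. Write $\mathrm{St}$ for the Steinberg representation.

**(F1) Galois representations** [C, T1, Sk]. Each $\pi\in\mathcal A$ has an associated representation $\rho_\pi:G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_\ell)$ of determinant $\varepsilon$, with the following properties.

- At $v\nmid\ell$, the conductors of $\pi_v$ and $\rho_\pi|_{G_v}$ agree. If $\pi_v$ is unramified, then $\operatorname{tr}\rho_\pi(\mathrm{Frob}_v)$ is the eigenvalue of $T_v$.
- At any finite $v$, if $\pi_v=\mathrm{St}\otimes\chi$ with $\chi^2=1$, then $\rho_\pi|_{G_v}$ has a stable line with character $\varepsilon\chi$ and quotient $\chi$.
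- If $v\mid\ell$ and $\pi_v$ is unramified, then $\rho_\pi|_{G_v}$ is crystalline with Hodge–Tate weights $0,1$. Its stable lattices therefore come from $\ell$-divisible groups [Ki].

We write $\bar\rho_\pi$ for the semisimplified reduction.

**(F2) Jacquet–Langlands** [JL]. Let $B/F$ be a totally definite quaternion algebra and let $P$ be the algebraic group $B^\times/F^\times$. The locally constant functions on $P(F)\backslash P(\mathbb A_f)$ form a multiplicity-free sum of irreducible representations $\Pi$.

The one-dimensional $\Pi$ have the form $\chi\circ\mathrm{Nrd}$ with $\chi^2=1$. The others correspond bijectively to the $\pi\in\mathcal A$ that are discrete series wherever $B$ ramifies. At split places $\Pi_v=\pi_v$. At ramified places $\chi\circ\mathrm{Nrd}$ corresponds to $\mathrm{St}\otimes\chi$.

At a ramified place, let $\mathfrak P$ be the maximal ideal of the maximal order of $B_v$. If $\dim\Pi_v>1$ and $\pi_v$ has conductor exponent at most $2$, then $\Pi_v$ is trivial on $1+\mathfrak P$ [BH, §56].

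**(F3) Iwahori vectors.** Let $I\subset\mathrm{PGL}_2(\mathcal O_v)$ be the upper triangular Iwahori subgroup, $\varpi$ a uniformizer, and $w=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$. An infinite-dimensional irreducible $\pi_v$ with $\pi_v^I\ne0$ is of one of two kinds.

- It is unramified. Then $\dim\pi_v^I=2$, and $w$ has eigenvalues $1$ and $-1$.
- It is $\mathrm{St}\otimes\chi$ with $\chi$ unramified. Then $\dim\pi_v^I=1$, the element $w$ acts by $-\chi(\varpi)$, and $[I\,\mathrm{diag}(\varpi,1)\,I]$ acts by $\pm1$.

**(F4) Modularity** [FLS, Theorem 5]. Outside finitely many $j$-invariants, all elliptic curves over $F$ are modular.

We also use Tate duality and the Greenberg–Wiles formula [NSW, Chapters VII–VIII].

## 3. A residual representation

It suffices to find one field $K$ for every choice of data in Theorem A. Indeed, any finite list of fields can be excluded by requiring $K$ to be inert at a new place that splits in all of them.

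Enlarge $S$, with arbitrary conditions, so that it contains all places above $6\ell$. Then add two new places $v_1,v_2$ with $\mathrm Nv_1\equiv1\pmod\ell$. Let $K_{v_1}$ be the unramified quadratic field extension. We will choose $K_{v_2}$ in §6.

**Lemma 1.** *There is a modular semistable elliptic curve $E/F$ with squarefree minimal discriminant and split multiplicative reduction at all $v\in S$, such that the image of $G_F$ on $E[\ell]$ contains $\mathrm{SL}_2(\mathbb F_\ell)$.*

*Proof.* The curve $E_t:y^2+xy=x^3+t$ has $c_4=1$ and $\Delta=-t(1+432t)$. It is therefore semistable for $t\in\mathcal O_F\setminus\{0\}$. It is split multiplicative at primes dividing $t$.

The map $t\mapsto j(E_t)$ has degree two, and $\mathrm{SL}_2(\mathbb F_\ell)$ has no subgroup of index two. So the geometric monodromy group on $E_t[\ell]$ is $\mathrm{SL}_2(\mathbb F_\ell)$. By Hilbert irreducibility and Chebotarev, there are $t_0\in F$ and a prime $\mathfrak q\notin S$ such that $t_0$ and $\Delta(t_0)$ are $\mathfrak q$-units and $\mathrm{Frob}_{\mathfrak q}$ acts irreducibly on $E_{t_0}[\ell]$.

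Fix a congruence class in $\mathcal O_F$ on which $t\equiv t_0\pmod{\mathfrak q}$ and $v(t)=1$ for all $v\in S$. For $t$ in this class, the image of $G_F$ on $E_t[\ell]$ is irreducible. It contains an element of order $\ell$, coming from inertia at $v_1$. Hence it contains $\mathrm{SL}_2(\mathbb F_\ell)$.

Now sieve the $t$ in this class whose conjugates have absolute value at most $Y$. For $\mathfrak p\notin S\cup\{\mathfrak q\}$, the condition $\mathfrak p^2\mid\Delta$ removes two classes modulo $\mathfrak p^2$. It removes $O(Y^n/\mathrm N\mathfrak p^2)$ elements, uniformly in $\mathfrak p$, because an ideal $\mathfrak a$ has $O(Y^n/\mathrm N\mathfrak a)$ nonzero elements of size $O(Y)$.

So the $t$ with $\Delta$ squarefree have relative density $\prod_{\mathfrak p}(1-2\,\mathrm N\mathfrak p^{-2})>0$. By (F4), one of them gives a modular curve. ∎

Fix $E$. Let $V=E[\ell]$, let $\bar\rho$ be the action of $G_F$ on $V$, and let $\Sigma\supset S$ be the set of bad places. For $v\in\Sigma\setminus S$ put $K_v=F_v\times F_v$.

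At $v\in\Sigma$, the curve $E$ is the twist of a Tate curve by an unramified character $\delta_v$ with $\delta_v^2=1$. We have $\delta_v=1$ for $v\in S$. There is an exact sequence
$$0\to\mathbb F_\ell(\omega\delta_v)\to V\to\mathbb F_\ell(\delta_v)\to0.\tag{2}$$
Its class in $F_v^\times/F_v^{\times\ell}$ is that of the Tate parameter, which is a uniformizer. So (2) is nonsplit, and its subobject $V_v^+$ is the only stable line, even after extending scalars.

**Lemma 2.** *Let $\pi\in\mathcal A$ satisfy $\bar\rho_\pi\cong\bar\rho$, and let $v\in\Sigma$.*

(a) *If $\pi_v=\mathrm{St}\otimes\chi$, then $\chi=\delta_v$.*

(b) *If $\pi_v^I\ne0$, then $\pi_v=\mathrm{St}\otimes\delta_v$.*

(c) *If $v\nmid\ell$, then $\pi_v$ has conductor exponent at most $2$.*

*Proof.* (a) Uniqueness of the stable line gives $\chi\equiv\delta_v$. Both characters take values $\pm1$, so they are equal.

(b) By (F3) and (a), we need only exclude unramified $\pi_v$. For $v\nmid\ell$ this is clear, since $\bar\rho$ is ramified at $v$.

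For $v\mid\ell$, (F1) would give a finite flat model $\mathcal G$ of $V$ over $\mathcal O_v$. Let $\mathcal G_1$ be the closure of $V_v^+=\mu_\ell$. The generator of $V/V_v^+$ extends to an $\mathcal O_v$-point of $\mathcal G/\mathcal G_1$, whose fibre is a $\mathcal G_1$-torsor. The generic isomorphism $\mathcal G_1\to\mu_\ell$ extends over $\mathcal O_v$, since it is a point of the finite Cartier dual. Pushing out the torsor shows that the class of (2) comes from
$$H^1_{\rm fppf}(\mathcal O_v,\mu_\ell)=\mathcal O_v^\times/\mathcal O_v^{\times\ell}.$$
This is a contradiction.

(c) Wild inertia acts trivially on $V$, and the kernel of reduction is a pro-$\ell$ group. So $\rho_\pi$ is tamely ramified at $v$. ∎

## 4. Killing a Selmer group

Call a prime $r\notin\Sigma$ *auxiliary* if $\bar\rho(\mathrm{Frob}_r)$ has eigenvalues $1$ and $-1$. Then $\mathrm Nr\equiv-1\pmod\ell$. Put $\delta_r=1$ and let $V_r^+$ be the $(-1)$-eigenline. There is again a sequence (2), now split.

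Let $A=\mathrm{ad}^0V$ and $A^*=\mathrm{Hom}(A,\mu_\ell)$. Both are irreducible of dimension three. For $v\in\Sigma$ or $v$ auxiliary, define
$$\mathfrak n_v=\mathrm{Hom}(V/V_v^+,V_v^+)\subset A,\qquad L_v=\operatorname{im}\big(H^1(G_v,\mathfrak n_v)\to H^1(G_v,A)\big).$$
Note that $\mathfrak n_v\cong\mu_\ell$.

Let $Q$ be a finite set of auxiliary primes. Let $\mathrm{Sel}_Q\subset H^1(G_F,A)$ consist of the classes that lie in $L_v$ for $v\in\Sigma\cup Q$ and are unramified elsewhere. Define $\mathrm{Sel}_Q^*\subset H^1(G_F,A^*)$ by the orthogonal local conditions.

**Lemma 3.** *We have $\dim\mathrm{Sel}_Q\le\dim\mathrm{Sel}_Q^*$. All classes in either group are unramified at $v_1$.*

*Proof.* Write $h^i_v=\dim H^i(G_v,-)$. Put $d_v=[F_v:\mathbb Q_\ell]$ if $v\mid\ell$, and $d_v=0$ otherwise. The long exact sequence and Kummer theory give
$$\dim L_v-h_v^0(A)=h_v^1(\mu_\ell)-h_v^0(\mu_\ell)-h_v^0(A/\mathfrak n_v)=1+d_v-h_v^0(A/\mathfrak n_v).\tag{3}$$
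The upper triangular matrices give an invariant line in $A/\mathfrak n_v$, so (3) is at most $d_v$. At each real place $h^0_v(A)=1$. Neither $A$ nor $A^*$ has global invariants. The Greenberg–Wiles formula therefore gives
$$\dim\mathrm{Sel}_Q-\dim\mathrm{Sel}_Q^*=\sum_{v\in\Sigma\cup Q}\big(\dim L_v-h_v^0(A)\big)-n\le0.$$

On $G_{v_1}$ we have $\bar\rho=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, where $b$ is a ramified homomorphism. The group $H^1(G_{v_1},\mathfrak n_{v_1})=\mathrm{Hom}(G_{v_1},\mathbb F_\ell)$ is spanned by $b$ and an unramified homomorphism. In $A$, the cocycle $b$ is the coboundary of a diagonal matrix. Hence $L_{v_1}\subset H^1_{\rm ur}(G_{v_1},A)$.

Since $h^0_{v_1}(A/\mathfrak n_{v_1})=1$, equation (3) shows that both spaces have dimension $h^0_{v_1}(A)$. So they are equal, and $L_{v_1}^\perp=H^1_{\rm ur}(G_{v_1},A^*)$. ∎

**Proposition 4.** *There is a finite set $Q$ of auxiliary primes with $\mathrm{Sel}_Q=0$.*

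*Proof.* Suppose $0\ne\phi\in\mathrm{Sel}_Q$. It suffices to find $r$ with $\mathrm{Sel}_{Q\cup\{r\}}\subsetneq\mathrm{Sel}_Q$. By Lemma 3 there is a nonzero $\psi\in\mathrm{Sel}^*_Q$. Choose cocycles representing $\phi$ and $\psi$.

Let $L=F(E[\ell])$. Neither class restricts to zero on $G_L$. Indeed, such a class would be inflated from $\mathrm{Gal}(L/F)$. By Lemma 3 and injectivity of inflation, it would vanish on the inertia subgroup of $\mathrm{Gal}(L/F)$ at $v_1$. That subgroup is a Sylow $\ell$-subgroup, so the class would be zero.

By irreducibility, the homomorphisms $\phi:G_L\to A$ and $\psi:G_L\to A^*$ are therefore surjective.

Let $c$ be a complex conjugation, let $V'$ be its $(-1)$-eigenline on $V$, and put $\mathfrak n=\mathrm{Hom}(V/V',V')$. The two functions
$$\tau\mapsto(1+c)\big(\phi(\tau)+\phi(c)\big)\in A^{c=1},\qquad\tau\mapsto\big(\psi(\tau)+\psi(c)\big)\big|_{\mathfrak n}$$
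map $G_L$ onto one-dimensional spaces. Each vanishes on a set of measure $1/\ell$. Since $2/\ell<1$, there is a $\tau$ at which neither vanishes.

Choose $r\notin\Sigma\cup Q$ with Frobenius $\tau c$ in the finite extension cut out by $\bar\rho$, $\phi$ and $\psi$. Then $r$ is auxiliary and $\mathfrak n_r=\mathfrak n$.

The first nonvanishing shows that $\phi(\mathrm{Frob}_r)\notin(c-1)A$, so the localization $\phi_r$ is nonzero. The group $G_r$ acts trivially on $\mathrm{Hom}(\mathfrak n_r,\mu_\ell)$, so the second shows that $\psi_r$ has nonzero image in the $H^1$ of that module. By local duality, $\psi_r\notin L_r^\perp$.

Let $\xi\in\mathrm{Sel}_{Q\cup\{r\}}$. Global reciprocity gives $\langle\xi_r,\psi_r\rangle=0$. Since $\dim L_r\le h^1_r(\mu_\ell)=1$, this forces $\xi_r=0$. Hence $\xi\in\mathrm{Sel}_Q$ and $\xi\ne\phi$. ∎

## 5. The dimension count

Let $\mathcal A_Q$ be the set of $\pi\in\mathcal A$ such that

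- $\bar\rho_\pi\cong\bar\rho$;
- $\pi_v=\mathrm{St}\otimes\delta_v$ for $v\in\Sigma\cup Q$;
- $\pi$ is unramified at all other finite places.

**Proposition 5.** *If $\mathrm{Sel}_Q=0$, then $\#\mathcal A_Q\le1$.*

*Proof.* Take two members. Realize their Galois representations $\rho_1,\rho_2$ over the integers $\mathcal O$ of a finite extension of $\mathbb Q_\ell$. Let $\lambda$ be a uniformizer and $k$ the residue field. We may assume that both representations reduce to $\bar\rho\otimes k$.

Suppose $\rho_1\equiv\rho_2\pmod{\lambda^m}$ with $m\ge1$. Then
$$\rho_2\equiv(1+\lambda^m\xi)\rho_1\pmod{\lambda^{m+1}}$$
for a cocycle $\xi$. It takes values in $A\otimes k$ because the determinants agree, and it is unramified outside $\Sigma\cup Q$.

Let $v\in\Sigma\cup Q$. By (F1), $\rho_i|_{G_v}$ has a saturated line $\Lambda_i$ with character $\varepsilon\delta_v$ and quotient $\delta_v$. Choose $g\in G_v$ with $\bar\rho(g)\ne\delta_v(g)$. Then $\Lambda_i$ is the image of $\rho_i(g)-\delta_v(g)$. So the two lines agree modulo $\lambda^m$, and both reduce to $V_v^+\otimes k$.

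Conjugating $\rho_2|_{G_v}$ by a matrix congruent to $1$ modulo $\lambda^m$, we can make the lines equal. This changes $\xi|_{G_v}$ by a coboundary, after which it takes values in $\mathfrak n_v\otimes k$.

Thus $[\xi]\in\mathrm{Sel}_Q\otimes k=0$, and after a global conjugation $\rho_1\equiv\rho_2\pmod{\lambda^{m+1}}$. By induction the traces of $\rho_1$ and $\rho_2$ are equal. Strong multiplicity one finishes the proof. ∎

Every quaternion algebra $B$ below is totally definite and ramified at $v_1$. Then
$$P(F)\text{ has no element of order }\ell.\tag{4}$$
For if $\gamma$ had order $\ell$, then $\gamma/\bar\gamma$ would be a primitive $\ell$-th root of unity, so $F(\gamma)=F(\zeta_\ell)$. But $v_1$ splits in this field, so the field does not embed in $B$.

**Proposition 6.** *For every finite set $Q$ of auxiliary primes, $\mathcal A_Q\ne\emptyset$.*

*Proof.* The curve $E$ gives a member of $\mathcal A_\emptyset$. Suppose $\pi\in\mathcal A_Q$, and let $r\notin Q$ be auxiliary.

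Let $B$ have finite ramification set $Q\cup\{v_1\}$ or $Q\cup\{v_1,v_2\}$, according to parity. Define $U=\prod U_v$ by taking $U_v=P(F_v)$ where $B$ ramifies, $U_v=I$ at the other places of $\Sigma$, and $U_v=\mathrm{PGL}_2(\mathcal O_v)$ elsewhere. Let $U'$ be obtained by replacing $U_r$ with $I$.

Let $M_0$ be the module of $\mathbb Z_\ell$-valued functions on $P(F)\backslash P(\mathbb A_f)/U$. Let $M_1$ be the module of such functions of level $U'$ on which $w\in P(F_r)$ acts by $-1$. Define $d:M_0\to M_1$ and $d^*:M_1\to M_0$ by
$$df(x)=f(x)-f(xw),\qquad d^*\varphi(x)=\sum_{u\in U_r/I}\varphi(xu).$$
Then $d^*d=\mathrm Nr+1-T_r$.

Pair functions by summing over double cosets, weighting each by the reciprocal of the order of its stabilizer. On $M_1$ include a factor $\frac12$. These pairings are perfect by (4), and $d$ and $d^*$ are adjoint.

The operators $T_{\mathfrak p}$ for $\mathfrak p\notin\Sigma\cup Q\cup\{r\}$ are self-adjoint and commute with $d$ and $d^*$. Localize at the maximal ideal $\mathfrak m$ generated by $\ell$ and the $T_{\mathfrak p}-a_{\mathfrak p}(E)$. The pairings remain perfect.

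*The map $d$ is injective on $M_{0,\mathfrak m}/\ell$.* A function in the kernel is invariant under $U_r$ and $w$, hence under $P(F_r)$. By strong approximation it factors, through the reduced norm, through a finite quotient of the idele class group of exponent at most $2$. So $T_{\mathfrak p}$ acts on it as $\mathrm N\mathfrak p+1$ whenever $\mathfrak p$ splits completely in the corresponding extension $F'$.

The group $\bar\rho(G_{F'})$ still contains $\mathrm{SL}_2(\mathbb F_\ell)$. We may therefore take $\bar\rho(\mathrm{Frob}_{\mathfrak p})=-1$. Then $T_{\mathfrak p}-\mathrm N\mathfrak p-1\equiv-4\pmod{\mathfrak m}$ is invertible, so the function is zero.

*The map $d:M_{0,\mathfrak m}\to M_{1,\mathfrak m}$ is not surjective.* Otherwise $d$ and its adjoint would both be isomorphisms. But $\pi$ contributes to $M_{0,\mathfrak m}$, and the corresponding eigenvalue of $d^*d$ reduces to $\mathrm Nr+1-\operatorname{tr}\bar\rho(\mathrm{Frob}_r)=0$.

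So the cokernel of $d$ is nonzero and torsion-free, and $\operatorname{rank}M_{1,\mathfrak m}>\operatorname{rank}M_{0,\mathfrak m}$.

Every representation contributing to these modules has residual representation $\bar\rho$, so it is infinite-dimensional. By (F3), those unramified at $r$ contribute equally to the two ranks. Hence some $\pi'$ with $\pi'_r=\mathrm{St}$ contributes to $M_{1,\mathfrak m}$. By the choice of $U$ and Lemma 2(b), it lies in $\mathcal A_{Q\cup\{r\}}$. ∎

From now on fix $Q$ with $\mathrm{Sel}_Q=0$. Then
$$\#\mathcal A_Q=1.\tag{5}$$

## 6. Proof of Theorem A

Let $B$ be the totally definite quaternion algebra whose finite ramification set is
$$Q\cup\{v\in\Sigma:K_v\text{ is a field}\}.$$
We choose $K_{v_2}$ split or nonsplit so that this algebra exists.

### Local test functions

**Lemma 7.** *For each $v\in\Sigma$ there are a compact open subgroup $U_v\subset P(F_v)$ and an element $g_v\in P(F_v)$ with the following properties.*

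(i) *Every $\gamma\in U_vg_vU_v$ satisfies $F_v[\gamma]\cong K_v$.*

(ii) *Suppose $\Pi$ corresponds to $\pi\in\mathcal A$ with $\bar\rho_\pi\cong\bar\rho$. The trace of $[U_vg_vU_v]$ on $\Pi_v^{U_v}$ is $\pm1$ if $\pi_v=\mathrm{St}\otimes\delta_v$, and is $0$ otherwise.*

*Proof.* **Case 1: $K_v$ is split.** Take $U_v=I$ and $g_v=\mathrm{diag}(\varpi,1)$. Each element of the double coset is represented by a matrix with unit trace and determinant of valuation one. Hensel's lemma gives (i). Lemma 2(b) and (F3) give (ii).

**Case 2: $K_v$ is a field and $v\nmid2$.** Let $U_v$ be the kernel of
$$\mathrm{Nrd}:P(F_v)\to F_v^\times/F_v^{\times2}.$$
If $K_v$ is unramified, let $a$ be a nonsquare unit. Otherwise write $K_v=F_v(\sqrt{-a})$ with $a$ a uniformizer. Choose $g_v$ of reduced norm $a$.

Every element of $g_vU_v$ has a representative $\gamma$ of norm $a$. In the unramified case, the residue of $\gamma$ has nonsquare norm, so it does not lie in the residue field of $F_v$. In the ramified case, $\gamma\in\mathfrak P$, so $\mathrm{Trd}(\gamma)^2-4a\in-aF_v^{\times2}$. This proves (i).

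If $\Pi_v^{U_v}\ne0$, then $\Pi_v=\chi\circ\mathrm{Nrd}$ with $\chi^2=1$, and the trace is $\chi(a)$. Lemma 2(a) gives (ii).

**Case 3: $K_v$ is a field and $v\mid2$.** Embed $K_v$ in $B_v$.

- If $K_v$ is ramified, let $g_v$ be a uniformizer of $K_v$, and put $C=\{1\}$.
- If $K_v$ is unramified, choose $g_v\in1+\varpi\mathcal O_{K_v}$ outside $F_v$, and let $C$ be the group of roots of unity of odd order in $K_v$.

In both cases every element of the finite set $g_vC$ generates $K_v$. Let $U_v$ be the image of $C(1+\mathfrak P^m)$, which is normalized by $g_v$. The square class of a nonzero discriminant is locally constant, so (i) holds for large $m$.

If $\dim\Pi_v=1$, then $\Pi_v=\delta_v\circ\mathrm{Nrd}$ by Lemma 2(a). This character is trivial on $U_v$, and the trace is $\pm1$.

Otherwise Lemma 2(c) and (F2) show that $\Pi_v$ factors through $B_v^\times/F_v^\times(1+\mathfrak P)$. This group is dihedral of order $2(\mathrm Nv+1)$, so $\dim\Pi_v=2$. In the ramified case $U_v$ acts trivially and $g_v$ is a reflection, which has trace $0$. In the unramified case $C$ maps onto the rotations, so $\Pi_v^{U_v}=0$. ∎

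Put $U_r=P(F_r)$ for $r\in Q$, and $U_v=\mathrm{PGL}_2(\mathcal O_v)$ for $v\notin\Sigma\cup Q$. Set
$$U=\prod_vU_v,\qquad\Theta=\prod_{v\in\Sigma}[U_vg_vU_v].$$
For $\mathfrak p\notin\Sigma\cup Q$, let $\tau(\mathfrak p)\in\mathbb Z$ be the trace of $\Theta T_{\mathfrak p}$ on the functions on the finite set $P(F)\backslash P(\mathbb A_f)/U$.

### The spectral side

**Lemma 8.** *There is a prime $\mathfrak p$ with $\ell\nmid\tau(\mathfrak p)$.*

*Proof.* Put $\rho_\Pi=\rho_\pi$ when $\Pi$ corresponds to $\pi$, and $\rho_\Pi=\chi\oplus\chi\varepsilon$ when $\Pi=\chi\circ\mathrm{Nrd}$. Then
$$\tau(\mathfrak p)=\sum_{\Pi^U\ne0}t(\Pi)\operatorname{tr}\rho_\Pi(\mathrm{Frob}_{\mathfrak p}),\qquad t(\Pi)=\operatorname{tr}(\Theta\mid\Pi^U).$$
Each $t(\Pi)$ is an algebraic integer, because $\Theta$ is given by an integer matrix.

Reduce the function $\sum_\Pi t(\Pi)\operatorname{tr}\rho_\Pi$ on $G_F$ to $\overline{\mathbb F}_\ell$, and expand it in traces of irreducible representations. The coefficient of $\operatorname{tr}\bar\rho$ is the reduction of the sum of the $t(\Pi)$ with $\bar\rho_\Pi\cong\bar\rho$.

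By Lemma 7(ii) and the choice of $U$ outside $\Sigma$, only members of $\mathcal A_Q$ contribute to this sum, and each contributes $\pm1$. By (5), the coefficient is $\pm1$.

Traces of distinct irreducible representations over an algebraically closed field are linearly independent. So the reduced function is nonzero, and Chebotarev's theorem gives $\mathfrak p$. ∎

### The geometric side

Fix this $\mathfrak p$. Let $f$ be the characteristic function of the double coset defining $\Theta T_{\mathfrak p}$, and give $U$ volume one. Summing the diagonal entries of the operator and grouping by conjugacy classes of $P(F)$ gives
$$\tau(\mathfrak p)=\sum_{\{\gamma\}}\int_{Z_\gamma\backslash P(\mathbb A_f)}f(x^{-1}\gamma x)\,dx,\tag{6}$$
where $Z_\gamma$ is the centralizer of $\gamma$ in $P(F)$.

Suppose $\gamma$ contributes. By Lemma 7(i) it is noncentral, and $K=F(\gamma)$ has the prescribed completions. It is a CM extension because $B$ is totally definite.

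Let $T$ be the torus $K^\times/F^\times$. The index $e=[Z_\gamma:T(F)]$ is $1$ or $2$. With $W_x=T(\mathbb A_f)\cap xUx^{-1}$, the contribution of $\gamma$ is
$$\frac1e\sum_{x\in T(\mathbb A_f)\backslash P(\mathbb A_f)/U}f(x^{-1}\gamma x)\,\frac{\#\big(T(F)\backslash T(\mathbb A_f)/W_x\big)}{\#\big(T(F)\cap W_x\big)}.\tag{7}$$
The denominators divide the orders of the finite groups $P(F)\cap xUx^{-1}$. So they are bounded, and they are prime to $\ell$ by (4). All terms are nonnegative, so only finitely many terms in (6) and (7) are nonzero.

Each $W_x$ lies in the maximal compact subgroup $W$ of $T(\mathbb A_f)$. So each numerator in (7) is a multiple of $\#\big(T(F)\backslash T(\mathbb A_f)/W\big)$.

The image of $\widehat{\mathcal O}_K^\times$ has $2$-power index in $W$. Hence this last number has the same odd part as the order of $\operatorname{coker}(\mathrm{Cl}_F\to\mathrm{Cl}_K)$. The kernel of that map is killed by $2$, so this is the odd part of $h^-(K)$.

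If $\ell$ divided $h^-(K)$ for every contributing $K$, it would therefore divide $\tau(\mathfrak p)$. This contradicts Lemma 8 and proves Theorem A. ∎

*Proof of the Corollary.* Apply Theorem A with every place above $\ell$ inert. The rest is a standard argument (compare [N]).

Let $\Gamma=\mathrm{Gal}(K_\infty/K)$, and let $Y$ be the Galois group of the maximal unramified abelian pro-$\ell$ extension of $K_\infty$. Let $M$ be the largest subfield of that extension abelian over $K$.

The inertia groups in $\mathrm{Gal}(M/K)$ above $\ell$ are stable under complex conjugation and inject into $\Gamma$. So they lie in the plus part. Hence $Y^-_\Gamma=\mathrm{Gal}(M/K)^-$ is a quotient of $\mathrm{Cl}_K[\ell^\infty]^-=0$. Nakayama's lemma gives $Y^-=0$. ∎

## 7. Proof of Theorem B

The implication $2\Rightarrow1$ follows from (1), since $H(D)$ is $\ell$-integral.

Suppose condition 2 fails. For each $p\mid a$, choose a positive $m_p\equiv b\pmod{p^{v_p(a)}}$ with $\ell\nmid e_p(m_p)$.

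Theorem A gives a fundamental discriminant $-D$ with $\ell\nmid h(-D)$ such that $\mathbb Q(\sqrt{-D})$ and $\mathbb Q(\sqrt{-m_p})$ have the same completion at $p$, for each $p\mid a$. Thus $m_p=Dp^{2k_p}u_p^2$ with $u_p\in\mathbb Z_p^\times$. Here $k_p\ge0$ because $e_p(m_p)\ne0$.

Put $f_0=\prod_{p\mid a}p^{k_p}$. By the Chinese remainder theorem there is a unit class $s$ modulo $a\ell$ with $Df_0^2s^2\equiv b\pmod a$. Replacing $s$ by $-s$ if necessary, assume $s\not\equiv-2\pmod\ell$. Represent the class by a prime $s\nmid D$. Then (1) gives
$$H(Df_0^2s^2)=H(D)\,\Big(s+1-\big(\tfrac{-D}{s}\big)\Big)\prod_{p\mid a}e_p(m_p).$$
The middle factor is $s$ or $s+2$, so every factor is an $\ell$-adic unit. Hence condition 1 fails. ∎

## 8. Proof of Theorem C

Enlarge the set $S$ of prescribed primes so that it contains $2$ and an odd inert prime. Let $-D_0<0$ be a fundamental discriminant with the prescribed completions. Put
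$$M=\prod_{p\in S}p^6,\qquad N=4M^2,\qquad\kappa=[\mathrm{SL}_2(\mathbb Z):\Gamma_1(N)].$$
With $q=e^{2\pi iz}$, define
$$g(z)=\sum_m a(m)q^m=\sum_{m\equiv D_0\ (M)}H(m)q^m.$$

Zagier [Z] showed that $\sum H(m)q^m$ becomes modular of weight $3/2$ on $\Gamma_0(4)$ after adding a non-holomorphic part supported on the exponents $-k^2$. The inert prime excludes these exponents from our progression. So $g$ is a holomorphic modular form of weight $3/2$ on $\Gamma_1(N)$. Its coefficients are $\ell$-integral, and $a(0)=0$.

If $m\equiv D_0\pmod M$, then $m/D_0$ is a square in $\mathbb Q_p$ for all $p\in S$. Together with (1), this gives
$$m\le X,\quad a(m)\not\equiv0\pmod\ell\quad\Longrightarrow\quad m=Df^2\text{ with }D\in\mathcal D(X),\ f\in\mathbb Z.\tag{8}$$

For a prime $p\nmid N$ and $r\in(\mathbb Z/p)^\times$, put
$$g_p=\sum_ja(pj)q^j,\qquad g_{p,r}=\sum_{j\equiv r\ (p)}a(pj)q^j.$$
We use two standard facts [Sh, Propositions 1.3 and 1.5, Lemma 3.6].

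- The forms $g_p$ and $g(pz)$ have weight $3/2$ on $\Gamma_1(N)\cap\Gamma_0(p)$, with the same quadratic character.
- Twisting $g_p$ by a character $\chi$ modulo $p$ gives a form on $\Gamma_1(N)\cap\Gamma_0(p^2)$, with its character multiplied by $\chi^2$.

Expanding $g_{p,r}$ in twists shows that an element of $\Gamma_1(N)\cap\Gamma_0(p^2)$ with lower right entry $d$ sends $g_{p,r}$ to $\pm g_{p,rd^{-2}}$.

Every $g_{p,r}$ is nonzero modulo $\ell$. To see this, take $0<r<p$ and apply Theorem B to the progression
$$m\equiv D_0\pmod M,\qquad m\equiv pr\pmod{p^2}.$$
Condition 2 fails because all local factors of $D_0$ equal $1$ and $e_p(pr)=1$.

Finally we use Sturm's theorem [St]: a form of weight $k$ on a congruence subgroup of index $i$ that is nonzero modulo $\ell$ has order at most $ki/12$ modulo $\ell$.

### The exponent 1/2

This part follows [KO]. Let $p\equiv1\pmod{8M\cdot\kappa!}$. The form $g_p-p\,g(pz)$ is nonzero modulo $\ell$, since $g_{p,1}$ is. Sturm's theorem for its fourth power gives $1\le j\le\kappa p$ with
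$$a(pj)-p\,a(j/p)\not\equiv0\pmod\ell.$$

Suppose $j=pj'$. Then $j'\le\kappa$, so $p\nmid j'$ and $p$ splits in $\mathbb Q(\sqrt{-j'})$. Formula (1) gives $a(p^2j')=p\,a(j')$, a contradiction.

Thus $p\nmid j$, and (8) gives $D\in\mathcal D(\kappa p^2)$ with $p\mid D$.

Let $p$ range over the admissible primes between $\frac12\sqrt{X/\kappa}$ and $\sqrt{X/\kappa}$. For large $X$, each $D\le X$ has at most two such prime factors. Hence $\#\mathcal D(X)\gg\sqrt X/\log X$.

### The exponent 2/3

Let $p\nmid N$ be prime, and let $j_r$ be the order of $g_{p,r}$ modulo $\ell$. The product $\prod_rg_{p,r}^4$ is a modular form of weight $6(p-1)$ on $\Gamma_1(N)\cap\Gamma_0(p^2)$, a group of index $\kappa p(p+1)$. The product is nonzero modulo $\ell$, so Sturm's theorem gives
$$4\sum_rj_r\le\tfrac12(p-1)\,\kappa\,p(p+1).$$
Hence at least $(p-1)/2$ of the $j_r$ are at most $\kappa p^2$. They are distinct, because $j_r\equiv r\pmod p$. So at least $(p-1)/2$ multiples $m\le\kappa p^3$ of $p$ satisfy $a(m)\not\equiv0\pmod\ell$.

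Sum over the primes between $\frac12(X/\kappa)^{1/3}$ and $(X/\kappa)^{1/3}$. For large $X$, each $m\le X$ has at most three such prime factors. Therefore
$$\#\{m\le X:a(m)\not\equiv0\pmod\ell\}\gg\frac{X^{2/3}}{\log X}.$$
By (8), the left side is at most $\sum_{D\in\mathcal D(X)}\sqrt{X/D}$. This proves the weighted bound.

If $\#\mathcal D(X)=o(X^{2/3}/\log X)$, partial summation would give $\sum_{D\in\mathcal D(X)}D^{-1/2}=o(X^{1/6}/\log X)$. This contradicts the weighted bound and completes the proof. ∎
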